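\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\def\RR{{\mathbb{R}}}
\def\ZZ{{\mathbb{Z}}}
\def\cC{{\mathcal{C}}}
\def\scrS{{\mathscr{S}}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\del}{\partial}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theointro}{Theorem}
\newtheorem{corintro}[theointro]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{dfn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{example}[subsubsection]{Example}

\title{Smoothing piecewise linear symplectic maps and Lagrangian tori}
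\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension, a piecewise linear or piecewise smooth symplectic embedding of a star-shaped domain into a symplectic manifold is a limit of smooth symplectic embeddings, uniformly on compact sets. Thus piecewise linear symplectic maps are symplectic homeomorphisms, and the piecewise linear and smooth symplectomorphism groups of $\RR^{2n}$ have the same $\cC^0$-closure. Piecewise smooth symplectic isotopies of closed manifolds can be smoothed as well.

We also answer a question of Jauberteau, Rollin and Tapie. A locally flat polyhedral Lagrangian torus of $\RR^4$ is a limit of smooth Lagrangian tori, whereas the analogous statement fails in every higher genus. The smoothing is unique up to Hamiltonian isotopy, and is invariant under piecewise linear symplectomorphisms.
\end{abstract}

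\maketitle

\section{Introduction}

\subsection{Motivations and background}
A piecewise linear homeomorphism is called \emph{symplectic} if each of its affine pieces preserves the symplectic form. A polyhedral surface is called \emph{Lagrangian} if each of its faces is. Interest in these objects comes from numerical experiments with Lagrangian surfaces~\cite{JRT}, and from Eliashberg's proposal of a \emph{piecewise linear symplectic topology}, reported in~\cite{BD}. In both cases, one needs to know whether the piecewise linear theory describes the same geometry as the smooth one.

Most known results go from smooth objects to piecewise linear ones. Gratza approximated Hamiltonian diffeomorphisms of $\RR^{2n}$ by piecewise linear symplectomorphisms~\cite{Gra}. Jauberteau, Rollin and Tapie approximated isotropic tori by piecewise linear isotropic maps~\cite{JRT}, and Rollin improved this to a $\cC^1$-approximation by embedded tori~\cite{Rol}. Bertelson and Distexhe approximated symplectic forms by piecewise constant ones~\cite{BD}.

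This paper is about the opposite direction. The first two open questions of~\cite{JRT} ask whether a piecewise linear isotropic surface is close to a smooth one, and how much of the smooth theory of Lagrangian submanifolds survives in the piecewise linear setting, in particular for the Hamiltonian classification of tori. The lack of smoothing techniques is pointed out again in~\cite{Rol}. Polyhedral Lagrangian surfaces with four faces at each vertex were smoothed recently in~\cite{FP}; see also~\cite{AN}. For maps, the case of dimension $2$ is known, since all area preserving homeomorphisms of surfaces can be smoothed (cf.~\cite{Oh}). We are not aware of a general smoothing theorem in any higher dimension.

The usual methods fail for the following reasons.
\begin{enumerate}
\item Convolution does not preserve the symplectic condition. One may instead regularize a generating function. But there is no reason for such a function to exist near a vertex, where the affine pieces can be very far from each other.
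\item In differential topology one smooths a map one skeleton at a time, following Munkres~\cite{Mun}. At a vertex, the symplectic version of this method requires extending a contactomorphism of $S^{2n-1}$ over the ball. No general technique is available for this in high dimension.
\end{enumerate}
On the other hand, uniform limits of smooth symplectic maps are the subject of a rich theory, \emph{$\cC^0$ symplectic topology} (cf.~\cite{BO,HLS}). We show that piecewise linear symplectic maps belong to it.

\subsection{Statement of results}
Symplectic manifolds are smooth, without boundary and of dimension $2n$. An \emph{embedding} between two of them is an injective continuous map. A \emph{smooth triangulation} of a manifold is a homeomorphism with a locally finite simplicial complex, whose closed simplices are smoothly embedded in the manifold.

An embedding $f:(M,\omega)\to(M',\omega')$ is \emph{piecewise smooth} if it restricts to a smooth embedding on every closed simplex of some smooth triangulation of $M$. It is \emph{symplectic} if $f^*\omega'=\omega$ on every simplex of dimension $2n$. \emph{Piecewise linear} symplectic embeddings are the special case where $M$ and $M'$ are open subsets of $\RR^{2n}$, or flat tori, and where the simplices and the restrictions of $f$ are affine.

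\subsubsection{Symplectic maps}
We say that an embedding $f$ is \emph{smoothable on a compact set} $A$ if it is the uniform limit on $A$ of smooth symplectic embeddings, each defined on a neighborhood of $A$. It is \emph{locally smoothable} at a point if it is smoothable on a compact neighborhood of that point. Homeomorphisms which are smoothable on all compact sets are the \emph{symplectic homeomorphisms} of~\cite{BO}. Our main result is the following.

\begin{theointro}\label{theo:main}
Let $U\subset\RR^{2n}$ be a star-shaped open set and $M'$ any symplectic manifold of dimension $2n$. Every piecewise smooth symplectic embedding $f:U\to M'$ is smoothable on every compact subset of $U$.

If $M'=\RR^{2n}$, the approximations may be chosen to be restrictions of compactly supported Hamiltonian diffeomorphisms.
\end{theointro}

No assumption is made on the triangulation, or on the jumps of the derivative. Let $\scrS(\RR^{2n})$ be the closure of the group of smooth symplectomorphisms in the homeomorphism group of $\RR^{2n}$, for the compact-open topology.

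\begin{corintro}\label{cor:main}
\begin{enumerate}
\item A piecewise smooth embedding between symplectic manifolds is locally smoothable at every point if, and only if, it is symplectic.
\item The closure of the group of piecewise linear symplectomorphisms of $\RR^{2n}$ is exactly $\scrS(\RR^{2n})$.
\item If a finite disjoint union of star-shaped domains has a piecewise smooth symplectic embedding into $M'$, then each of its compact subsets has a neighborhood with a smooth symplectic embedding into $M'$.
\end{enumerate}
\end{corintro}

By (1), every atlas with piecewise linear symplectic transition maps is a $\cC^0$ symplectic atlas. One inclusion in (2) is Gratza's theorem. The equality says that symplectic homeomorphisms of $\RR^{2n}$ can be \emph{defined} from piecewise linear data alone. By (3), piecewise linear maps do no better than smooth ones in any embedding or packing problem for balls, ellipsoids or polydiscs.

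There is also a global statement. A \emph{piecewise smooth symplectic isotopy} of $M$ is a family $(f_t)_{t\in[0,1]}$ of piecewise smooth symplectic homeomorphisms, such that $(t,x)\mapsto(t,f_t(x))$ is piecewise smooth. It is \emph{Hamiltonian} if, for almost every $t$, its velocity is the Hamiltonian vector field of a Lipschitz function. For $M$ closed, $\overline{\Ham}(M)$ denotes the $\cC^0$-closure of the Hamiltonian group in the group of homeomorphisms.

\begin{theointro}\label{theo:isotopy}
Let $M$ be a closed symplectic manifold.
\begin{enumerate}
\item If $(f_t)$ is a piecewise smooth symplectic isotopy with $f_0=\id$, then $f_1$ is a uniform limit of smooth symplectomorphisms, symplectically isotopic to the identity. If the isotopy is Hamiltonian, then $f_1\in\overline{\Ham}(M)$.
\item Every piecewise smooth symplectic homeomorphism $M\to M'$ conjugates $\overline{\Ham}(M)$ onto $\overline{\Ham}(M')$.
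\end{enumerate}
\end{theointro}

\subsubsection{Polyhedral Lagrangian surfaces}
For isotropic surfaces of $\RR^{2n}$ with $n\geq3$, the smoothing question of~\cite{JRT} falls under Gromov's $h$-principle~\cite{Gro86}. The critical case is $n=2$. A \emph{polyhedral Lagrangian surface} is a closed connected topological surface $K\subset\RR^4$, which is the union of the triangles of a finite affine simplicial complex, each contained in a Lagrangian plane. It is \emph{locally flat} if it meets a small sphere about each vertex along an unknot.

\begin{theointro}\label{theo:surf}
Let $K\subset\RR^4$ be an orientable, locally flat, polyhedral Lagrangian surface. Its inclusion is a uniform limit of smooth Lagrangian embeddings if, and only if, $K$ is a torus. In that case $K=\Phi(L)$, for a smooth Lagrangian torus $L$ and some $\Phi\in\scrS(\RR^4)$.

Such surfaces $K$ exist in every genus $g\geq1$.
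\end{theointro}

We call $L$ a \emph{smoothing} of $K$. Together with Theorem~\ref{theo:main}, this gives a piecewise linear description of the Hamiltonian isotopy relation.

\begin{theointro}\label{theo:class}
The smoothing of a locally flat polyhedral Lagrangian torus is unique up to Hamiltonian isotopy. For two such tori $K_0$ and $K_1$, the following are equivalent:
\begin{enumerate}
\item their smoothings are Hamiltonian isotopic;
\item there are piecewise linear symplectomorphisms of $\RR^4$ whose restrictions to $K_0$ converge uniformly to a homeomorphism onto $K_1$.
\end{enumerate}
\end{theointro}

For instance, no piecewise linear symplectomorphism takes a polyhedral model of a product torus to a polyhedral model of a Chekanov torus~\cite{Che}.

\subsection{Open questions}
Our results leave the following problems open.
\begin{enumerate}
\item Does Theorem~\ref{theo:main} hold for all bi-Lipschitz maps which preserve the symplectic form almost everywhere, as considered in~\cite{Jok}? We use the triangulation in an essential way at \S\ref{sec:cross}.
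\item Which piecewise smooth symplectic homeomorphisms between closed manifolds are globally smoothable? We prove that they are all locally smoothable, but our global statement needs an isotopy.
\item Which polyhedral Lagrangian tori with knotted vertices can be smoothed?
\end{enumerate}

\subsection{Comments on the proofs}
We never smooth the cone at a vertex. Instead, we use a translation to slide a small ball from a place where $f$ is known to be smoothable to a place where it is not. Seen in the target, this motion is the flow of a Lipschitz Hamiltonian, and the problem is to approximate this flow \emph{uniformly} by smooth ones. Regularizing the Hamiltonian gives the wrong velocity near the singular set, and some orbits may be trapped there. Two devices deal with these orbits.

The first one is an \emph{averaging} argument. Where $f$ is already known to be locally smoothable, we may conjugate by Hamiltonian diffeomorphisms of the source. This moves the set where errors occur. If many different conjugations are used in turn, \emph{every} point suffers an error during a small fraction of the time only.

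The second one deals with the simplex across which we want to extend the smoothing. From time to time we apply a tiny translation of the target. It pushes the trapped points into an adjacent top dimensional simplex, from which they never come back.

An induction on the skeleta gives local smoothability. Theorem~\ref{theo:main} follows by applying the averaging argument to the dilations of $U$, in the spirit of the Alexander trick. The proof uses no holomorphic curves, and gives no control on the derivatives of the approximations.

Theorems~\ref{theo:surf} and~\ref{theo:class} use, in addition, the classification of Legendrian unknots~\cite{EF} and the nearby Lagrangian theorem for the torus~\cite{DGI}. The idea of testing smoothability on the Legendrian links of the vertices appears in~\cite{AN}.

\subsection{Organization of the paper}
Basic facts are gathered at \S\ref{sec:basic}. The averaging argument is the object of \S\ref{sec:average}. At \S\ref{sec:cross} we prove local smoothability and deduce Theorem~\ref{theo:main}, Corollary~\ref{cor:main} and Theorem~\ref{theo:isotopy}. Polyhedral Lagrangian surfaces are treated at \S\ref{sec:surf}.

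\section{Smoothable maps}\label{sec:basic}

\subsection{Conventions}
The Hamiltonian vector field of $H$ is defined by $\iota_{X_H}\omega=dH$. The group generated by the flows of compactly supported, time dependent, smooth Hamiltonians on an open set $O$ is denoted $\Ham_c(O)$.

Each manifold is given an embedding into a Euclidean space, which is the inclusion for open subsets of $\RR^{2n}$. It is used to measure distances, denoted $d$, and to compare tangent vectors at different points. A \emph{null set} is a set of Lebesgue measure zero.

\subsection{Lipschitz properties}
\begin{lemma}\label{lemma:lip}
A piecewise smooth embedding and its inverse are locally Lipschitz.
\end{lemma}
\begin{proof}
If a convex set is covered by finitely many closed sets, a map which is $L$-Lipschitz on each of them is $L$-Lipschitz, as one sees along segments. We apply this in charts, to the simplices and to their images.
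\end{proof}

We shall use two classical facts about forms with locally bounded measurable coefficients, the differential being understood in the sense of distributions.

First, the pullback of a smooth closed form by a Lipschitz map is closed, and pullback by a bi-Lipschitz map commutes with $d$ on locally bounded forms with locally bounded differential~\cite{Whi}.

Second, a current whose differential is smooth is the sum of a smooth form and an exact current~\cite{dR}. A distribution with locally bounded differential is a locally Lipschitz function. Hence a locally bounded $1$-form $\alpha$ with $d\alpha$ smooth can be written
\begin{equation}\label{eq:derham}
\alpha=\beta+dH,\qquad\text{with $\beta$ smooth and $H$ locally Lipschitz.}
\end{equation}

\subsection{Transport of Hamiltonian diffeomorphisms}
The next lemma is the only way in which local smoothability enters the averaging argument.

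\begin{lemma}\label{lemma:conj}
Let $f:U\to M'$ be an embedding which is locally smoothable at every point of an open set $O\subset U$, and let $\psi\in\Ham_c(O)$. Then $\Psi=f\psi f^{-1}$, extended by the identity, is a uniform limit of elements of $\Ham_c(M')$.
\end{lemma}
\begin{proof}
The conclusion is stable under composition, because the limits are uniformly continuous. By Banyaga's fragmentation lemma~\cite{Ban}, $\Ham_c(O)$ is generated by the subgroups $\Ham_c(B)$, where $B$ runs through any open cover of $O$. So we may assume that $\psi\in\Ham_c(B)$, where $B$ is a coordinate ball and $f$ is the uniform limit on $\overline B$ of smooth symplectic embeddings $g_j$.

Put $\Psi_j=g_j\psi g_j^{-1}\in\Ham_c(M')$. If $y=g_j(x)$ with $x\in B$, then
$$
d(\Psi_j(y),\Psi(y))\leq d\big(g_j(\psi x),f(\psi x)\big)+d\big(\Psi(f(x)),\Psi(g_j(x))\big),
$$
which tends to $0$ uniformly in $x$. For $j$ large, $g_j(B)$ contains the compact set $f(\mathrm{supp}\,\psi)$, by Brouwer degree theory. Hence the points outside $g_j(B)$ are fixed by both $\Psi_j$ and $\Psi$.
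\end{proof}

\section{Following an isotopy on average}\label{sec:average}

\subsection{Tame families}
Let $I$ be a compact interval, $U$ an open subset of $(M,\omega)$ and $\kappa$ a real number.

\begin{dfn}
A family of embeddings $f_t:U\to M'$, for $t\in I$, is \emph{tame of weight $\kappa$} if:
\begin{enumerate}
\item the map $(t,x)\mapsto(t,f_t(x))$ is a locally bi-Lipschitz homeomorphism from $I\times U$ onto an open subset of $I\times M'$;
\item this map is smooth outside a closed null set $\Sigma\subset I\times U$;
\item $f_t^*\omega'=e^{\kappa t}\omega$ outside $\Sigma$.
\end{enumerate}
\end{dfn}

For such a family, smoothability of $f_t$ always refers to the form $e^{\kappa t}\omega$ on $U$. We put
$$
\Sigma_t=\{x:(t,x)\in\Sigma\},\qquad X_t=(\del_tf_t)\circ f_t^{-1},\qquad\alpha_t=\iota_{X_t}\omega'.
$$
The vector field $X_t$ is smooth on $f_t(U\setminus\Sigma_t)$, and it is locally bounded, uniformly in $t$. A time $t$ is \emph{regular} if $\Sigma_t$ is null and $d\alpha_t=\kappa\omega'$ on $f_t(U)$, in the sense of distributions. The family is \emph{Hamiltonian} if $\kappa=0$ and $\alpha_t$ is exact for almost every $t$. For Hamiltonian families, we include the exactness of $\alpha_t$ in the definition of a regular time.

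\begin{lemma}\label{lemma:regular}
Almost every time is regular.
\end{lemma}
\begin{proof}
Almost every $\Sigma_t$ is null by Fubini's theorem. The pullback of $\omega'$ by $(t,x)\mapsto f_t(x)$ is the closed form $e^{\kappa t}\omega+dt\wedge f_t^*\alpha_t$. Testing against a countable dense set of forms on $U$, we get
$$
d(f_t^*\alpha_t)=\kappa e^{\kappa t}\omega=\kappa f_t^*\omega'
$$
for almost every $t$. It remains to pull this identity back by $f_t^{-1}$.
\end{proof}

\begin{example}\label{ex:families}
Let $f$ be a piecewise smooth symplectic embedding of an open subset of $\RR^{2n}$. By Lemma~\ref{lemma:lip}, the following families are tame wherever they are defined.
\begin{enumerate}
\item The family $f_t(x)=f(x+tv)$, where $v\in\RR^{2n}$. Here $\alpha_t=d(\ell\circ f^{-1})$ with $\ell=\omega(v,\cdot)$. The family is Hamiltonian and every time is regular.
\item The family $f_t(x)=f(e^tx)$, which has weight $2$. Here $\alpha_t=(f^{-1})^*\iota_R\omega$, where $R(x)=x$. Since $d\iota_R\omega=2\omega$, every time is regular.
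\end{enumerate}
A piecewise smooth symplectic isotopy is a tame family of weight $0$.
\end{example}

\subsection{A first approximation}
Regularizing the velocity gives a smooth flow which is accurate away from the singular set, and has bounded speed near it.

\begin{lemma}\label{lemma:step}
Let $(f_t)$ be a tame family and $A_1\subset U$ a compact set. There is a constant $C_1$ with the following property. Let $t_0$ be a regular time, $\theta\in(0,1)$, and $W$ an open neighborhood of $\Sigma_{t_0}\cap A_1$. Then there are $h_1>0$ and a smooth vector field $Y$ near $f_{t_0}(A_1)$, with $\mathcal L_Y\omega'=\kappa\omega'$, such that for all $s\leq t$ in $I\cap[t_0-h_1,t_0+h_1]$ the map
$$
e_{s,t}=f_t^{-1}\circ\varphi_Y^{t-s}\circ f_s
$$
is defined on $A_1$ and satisfies
\begin{align*}
d(e_{s,t}(y),y)&\leq C_1(t-s)&&\text{for }y\in A_1,\\
d(e_{s,t}(y),y)&\leq C_1\theta(t-s)&&\text{for }y\in A_1\setminus W.
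\end{align*}
Here $\varphi_Y$ is the flow of $Y$. If the family is Hamiltonian, $Y$ is the Hamiltonian vector field of a compactly supported function.
\end{lemma}
\begin{proof}
Let $A_2\subset U$ be a compact neighborhood of $A_1$. Write $\alpha_{t_0}=\beta+dH$ as in~\eqref{eq:derham}, with $\beta=0$ in the Hamiltonian case. Choose finitely many cutoff functions $\chi_i\geq0$, supported in charts contained in $f_{t_0}(A_2)$, with $\sum\chi_i=1$ near $f_{t_0}(A_1)$. We denote by a subscript $i,\epsilon$ the convolution at scale $\epsilon$ in the $i$-th chart, and put $G_\epsilon=\sum\chi_iH_{i,\epsilon}$. Since $H$ and $\beta$ are continuous and $\sum d\chi_i=0$, we have
$$
\beta+dG_\epsilon=\sum\chi_i\,(\alpha_{t_0})_{i,\epsilon}+o(1)
$$
uniformly near $f_{t_0}(A_1)$. Define $Y$ by $\iota_Y\omega'=\beta+dG_\epsilon$, so that $\mathcal L_Y\omega'=d\beta=\kappa\omega'$. For $\epsilon$ small, $|Y|\leq\Lambda$ near $f_{t_0}(A_1)$, where $\Lambda$ depends only on the family and on $A_2$. We may assume that $\Lambda$ also bounds the speed of $u\mapsto f_u(y)$ for $y\in A_1$. Moreover $|Y-X_{t_0}|\leq\theta$ on the compact set $f_{t_0}(A_1\setminus W)$, near which $\alpha_{t_0}$ is smooth.

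For $y\in A_1$ and $h_1$ small, consider the two curves
$$
u\longmapsto f_u(y)\quad\text{and}\quad u\longmapsto\varphi_Y^{u-s}(f_s(y)),\qquad u\in[s,t].
$$
They start at the same point and have speed at most $\Lambda$. The function $\del_uf_u(y)$ is continuous near the compact set $\{t_0\}\times(A_1\setminus W)$. Hence, for $h_1$ small and $y\notin W$, their velocities differ by at most $2\theta$. The distance between their endpoints is therefore at most $2\Lambda(t-s)$ in general, and at most $2\theta(t-s)$ if $y\notin W$. Finally, $f_t^{-1}$ is defined and Lipschitz on a neighborhood of $f_t(A_1)$, with size and constant independent of $t$.
\end{proof}

\subsection{Moving the singular set}
\begin{lemma}\label{lemma:shuffle}
Let $O\subset U$ be open, $A_0\subset O$ compact, $S\subset U$ a compact null set, and $\theta>0$. There are $r>0$ and $\psi_1,\dots,\psi_m\in\Ham_c(O)$, as $\cC^1$-close to the identity as we wish, such that for \emph{every} $x\in A_0$
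$$
\#\{j:\ d(\psi_j(x),S)\leq r\}\leq\theta m.
$$
\end{lemma}
\begin{proof}
Choose $K_1,\dots,K_p\in\cC^\infty_c(O)$ whose Hamiltonian vector fields span the tangent space at every point of $A_0$. Let $\psi^b$ be the time one map of $\sum b_iK_i$. If $Q\subset\RR^p$ is a small enough cube about $0$, then $b\mapsto\psi^b(x)$ is a submersion on $Q$ for every $x\in A_0$. Hence the set $\{b\in Q:\psi^b(x)\in S\}$ is null.

Put $\chi_r=\min\big(1,\max(0,2-d(\cdot,S)/r)\big)$. The mean of $\chi_r(\psi^b(x))$ over $b\in Q$ is a continuous function of $x\in A_0$, which decreases pointwise to $0$ as $r\to0$. By Dini's theorem, there is an $r$ for which it is at most $\theta/2$ on $A_0$. The Riemann sums of this mean over regular grids of $Q$ converge uniformly in $x$. We take $\psi_j=\psi^{b^j}$, where $b^1,\dots,b^m$ is a fine enough grid.
\end{proof}

\subsection{The averaging argument}
We can now get rid of the error near the singular set, at all points where the maps are known to be locally smoothable.

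\begin{prop}\label{prop:average}
Let $(f_t)$ be a tame family of weight $\kappa$ and $A\subset U$ a compact set. There is a constant $C$, depending only on the family and on $A$, with the following property.

Let $t_0$ be a regular time. Let $O\subset U$ be an open set such that $f_t$ is locally smoothable at every point of $O$, for all $t$ near $t_0$. Let $A_0\subset A\cap O$ be compact and $\eta>0$. Then there is $h>0$ such that, for all $s\leq t$ in $I\cap[t_0-h,t_0+h]$, there is a smooth embedding $\Gamma$ of a neighborhood of $f_s(A)$ into $M'$ with
$$
\Gamma^*\omega'=e^{\kappa(t-s)}\omega',
$$
for which $f_t^{-1}\Gamma f_s$ is defined on $A$ and
\begin{align*}
d(f_t^{-1}\Gamma f_s(x),x)&\leq C(t-s)&&\text{for }x\in A,\\
d(f_t^{-1}\Gamma f_s(x),x)&\leq\eta(t-s)&&\text{for }x\in A_0.
\end{align*}
If the family is Hamiltonian, we may take $\Gamma\in\Ham_c(M')$.
\end{prop}
\begin{proof}
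We may assume $s<t$. Choose compact sets $A'$ and $A_1$ in $U$, where $A'$ is a neighborhood of $A$ and $A_1$ is a neighborhood of $A'$. Let $C_1$ be given by Lemma~\ref{lemma:step}, and fix $\theta\in(0,1)$ with $(4C_1+1)\theta\leq\eta$.

Apply Lemma~\ref{lemma:shuffle} to $S=\Sigma_{t_0}\cap A_1$. We obtain $r$ and $\psi_1,\dots,\psi_m$. We may assume that $\psi_j$ and $\psi_j^{-1}$ are $2$-Lipschitz and that $\psi_j(A')\subset A_1$. Then apply Lemma~\ref{lemma:step}, with $W$ the open $r/2$-neighborhood of $S$, to obtain $Y$ and $h_1$. Choose $h\leq h_1$ so small that $8C_1h\leq r/2$, that the closed $4C_1h$-neighborhood of $A$ lies in $A'$, and that the smoothability assumption holds within $h$ of $t_0$.

Divide $[s,t]$ into $m$ equal intervals by $s=s_0<\dots<s_m=t$, and put
\begin{equation}\label{eq:gammaj}
\Gamma_j=\big(f_{s_j}\psi_j^{-1}f_{s_j}^{-1}\big)\circ\varphi_Y^{(t-s)/m}\circ\big(f_{s_{j-1}}\psi_jf_{s_{j-1}}^{-1}\big).
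\end{equation}
Seen in the source, this is a conjugate of the map of Lemma~\ref{lemma:step}:
$$
f_{s_j}^{-1}\,\Gamma_j\,f_{s_{j-1}}=\psi_j^{-1}\,e_{s_{j-1},s_j}\,\psi_j.
$$
Given $x=x_0\in A$, let $x_j$ be the image of $x_{j-1}$ by this map. As long as $x_{j-1}\in A'$, the point $x_j$ is defined and
\begin{equation}\label{eq:badstep}
d(x_j,x_{j-1})\leq2C_1(t-s)/m.
\end{equation}
By induction, all the $x_j$ lie in $A'$, and $d(x_j,x)\leq2C_1(t-s)\leq4C_1h$.

Assume now that $x\in A_0$. For all indices $j$ but at most $\theta m$ of them, we have $d(\psi_j(x),S)>r$. For such an index, $d(\psi_j(x_{j-1}),S)>r-8C_1h\geq r/2$. So $\psi_j(x_{j-1})\notin W$, and
$$
d(x_j,x_{j-1})\leq2C_1\theta(t-s)/m.
$$
Using~\eqref{eq:badstep} for the remaining indices, we find $d(x_m,x)\leq4C_1\theta(t-s)$.

The composition $\Gamma_m\cdots\Gamma_1$ thus satisfies the required estimates, but it is not smooth. By Lemma~\ref{lemma:conj}, the two outer factors of~\eqref{eq:gammaj} are uniform limits of elements of $\Ham_c(M')$. We replace them by close enough approximations and call $\Gamma$ the resulting composition. All the maps involved are continuous on open sets, and $A$ is compact. Hence $\Gamma$ is defined near $f_s(A)$, and we may assume that $f_t^{-1}\Gamma f_s(x)$ is within $\theta(t-s)$ of $x_m$ for all $x\in A$. The map $\Gamma$ is a smooth embedding which multiplies $\omega'$ by $e^{\kappa(t-s)}$. The proposition follows with $C=2C_1+1$.
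\end{proof}

\begin{cor}\label{cor:follow}
Let $(f_t)_{t\in[a,b]}$ be a tame family of weight $\kappa$, whose members are locally smoothable at every point. Assume that $\kappa=0$, or that every time is regular. For every compact set $A\subset U$ and every $\epsilon>0$, there is a smooth embedding $\Gamma$ of a neighborhood of $f_a(A)$ such that
$$
\Gamma^*\omega'=e^{\kappa(b-a)}\omega'\quad\text{and}\quad d(\Gamma f_a(x),f_b(x))\leq\epsilon\ \text{ for all }x\in A.
$$
If the family is Hamiltonian, we may take $\Gamma\in\Ham_c(M')$.
\end{cor}
\begin{proof}
Let $A'\subset U$ be a compact neighborhood of $A$ and let $\eta>0$. Choose a compact set $I'$ of regular times whose complement in $[a,b]$ has measure at most $\eta$; take $I'=[a,b]$ if every time is regular. Apply Proposition~\ref{prop:average} at each $t_0\in I'$, with $O=U$ and with both compact sets equal to $A'$.

By compactness of $I'$, if $[a,b]$ is divided finely enough, each interval $[s,t]$ of the subdivision which meets $I'$ comes with a map $\Gamma_{s,t}$ such that $f_t^{-1}\Gamma_{s,t}f_s$ moves the points of $A'$ by at most $\eta(t-s)$. The other intervals have total length at most $\eta$, and occur only if $\kappa=0$. For these we take $\Gamma_{s,t}=\id$. Then $f_t^{-1}f_s$ moves the points of $A'$ by at most $C'(t-s)$, where $C'$ does not depend on $\eta$.

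Let $\Gamma$ be the composition of the $\Gamma_{s,t}$. For $\eta$ small, the successive images of a point $x\in A$ stay in $A'$, and
$$
d(f_b^{-1}\Gamma f_a(x),x)\leq\eta(b-a)+C'\eta.
$$
We conclude by uniform continuity of $f_b$ on $A'$.
\end{proof}

\section{Crossing a simplex}\label{sec:cross}

\subsection{Local smoothability}
Most of this section is devoted to the following result.

\begin{theo}\label{theo:local}
A piecewise smooth symplectic embedding $f:M\to M'$ is locally smoothable at every point.
\end{theo}

Let $T^k$ be the $k$-skeleton of a triangulation adapted to $f$. The map $f$ is smooth outside $T^{2n-1}$. We argue by descending induction on $k$. Assume that $f$ is locally smoothable outside $T^k$, where $0\leq k\leq2n-1$, and let $x_0$ be an interior point of a $k$-simplex $\tau$. We have to show that $f$ is locally smoothable at $x_0$.

\subsubsection{The local model}
Using Darboux charts at $x_0$ and $f(x_0)$, we regard $f$ as a map from a small ball $U=B(x_0,6\rho)\subset\RR^{2n}$ to $\RR^{2n}$, with $T^k\cap U=\tau\cap U$. Let $\sigma$ be a simplex of dimension $2n$ containing $\tau$. For $\rho$ small, there are smooth functions $y_1,\dots,y_{2n-k}$ on $U$, with independent differentials, such that
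$$
\sigma\cap U=\{y_i\geq0\text{ for all }i\},\qquad\tau\cap U=\{y_i=0\text{ for all }i\}.
$$
Moreover $f|_{\sigma\cap U}$ extends to a diffeomorphism $\tilde f$ from $U$ onto an open set.

Choose $v\in\RR^{2n}$ with $dy_i(v)=2$ at $x_0$ for all $i$, and put $w=d\tilde f_{x_0}(v)$. Taking $\rho$ smaller, we have
\begin{equation}\label{eq:inward}
dy_i(v)\geq1\ \text{ on }U,\qquad d(y_i\circ\tilde f^{-1})(w)\geq1\ \text{ on }\tilde f(U).
\end{equation}
We measure the depth of a point inside $\sigma$ by
$$
\mu=\min_iy_i.
$$
This function vanishes on $\tau$, and $\sigma\cap U=\{\mu\geq0\}$. By~\eqref{eq:inward}, $\mu(p+sv)\geq\mu(p)+s$ for $s\geq0$. For $\rho$ small, there is $L\geq1$ such that $\mu$, $f$ and $f^{-1}$ are $L$-Lipschitz on $U$, $U$ and $f(U)$ respectively.

Fix $a>0$ with $a|v|\leq\rho$. The point $x_0-av$ does not lie on $\tau$. By the induction hypothesis, $f$ is smoothable on a closed ball $B$ centered at $x_0-av$, of radius at most $\rho$. We shall prove the following statement.

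\begin{prop}\label{prop:slide}
For every $\epsilon\in(0,\rho)$, there is $\Gamma\in\Ham_c(\RR^{2n})$ such that $f^{-1}\Gamma f$ is defined on $B$ and
$$
|f^{-1}\Gamma f(p)-(p+av)|\leq\epsilon\quad\text{for all }p\in B.
$$
\end{prop}

This completes the induction step. Indeed, let $g$ be a smooth symplectic embedding which is close enough to $f$ on $B$, the choice being made after that of $\Gamma$. Then $x\mapsto\Gamma(g(x-av))$ is a smooth symplectic embedding, within $2L\epsilon$ of $f$ on the ball $B+av$, which is centered at $x_0$.

\subsubsection{The drift}
Let $A$ be the closed ball of radius $4\rho$ about $x_0$. The family $f_t(x)=f(x+tv)$, for $t\in[0,a]$ and $x\in B(x_0,5\rho)$, is tame and Hamiltonian by Example~\ref{ex:families}. Let $C$ be the constant of Proposition~\ref{prop:average} for this family and for $A$.

Given $r\in(0,\rho)$ and $\eta\in(0,1/L]$, we apply that proposition at $t_0=0$, with
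$$
O=\{p\in B(x_0,5\rho):d(p,\tau)>r/2\},\qquad A_0=\{p\in A:d(p,\tau)\geq r\}.
$$
For $t|v|<r/2$, the map $f_t$ is locally smoothable at every point of $O$ by the induction hypothesis. So, for every small enough $s>0$, there is an element of $\Ham_c(\RR^{2n})$ whose conjugate $D$ by $f^{-1}$ satisfies
\begin{equation}\label{eq:drift}
|D(p)-p-sv|\leq
\begin{cases}
Cs&\text{for }p\in A,\\
\eta s&\text{for }p\in A\text{ with }d(p,\tau)\geq r.
\end{cases}
\end{equation}
We call $D$ the \emph{drift}. The constant $C$ does not depend on $r$, $\eta$ or $s$. We take $s$ so small that $Cs\leq r$, and introduce the sets
$$
E=\{\mu\geq-2Lr\}\quad\text{and}\quad E_+=\{\mu>Lr\}\subset E.
$$
Since $\mu$ is $L$-Lipschitz and vanishes on $\tau$, the points of $E_+\cap A$ are at distance more than $r$ from $\tau$.

\begin{lemma}\label{lemma:drift}
Let $p\in A$. If $d(p,\tau)\geq r$, then $\mu(D(p))\geq\mu(p)$. If $d(p,\tau)<r$, then $D(p)\in E$. In particular, $D(E\cap A)\subset E$ and $D(E_+\cap A)\subset E_+$.
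\end{lemma}
\begin{proof}
In the first case, $\mu(D(p))\geq\mu(p)+s-L\eta s\geq\mu(p)$. In the second case, $\mu(p)\geq-Lr$, so that $\mu(D(p))\geq-Lr-LCs\geq-2Lr$.
\end{proof}

\subsubsection{The kick}
For $\delta>0$ small, we define the \emph{kick} on $B(x_0,5\rho)$ by
$$
J(p)=f^{-1}\big(f(p)+\delta w\big).
$$
On a bounded set, a translation agrees with an element of $\Ham_c(\RR^{2n})$. So $J$ is, like $D$, the conjugate of such an element by $f^{-1}$. It is $L^2$-Lipschitz and
\begin{equation}\label{eq:kick}
|J(p)-p|\leq L|w|\delta.
\end{equation}

\begin{lemma}\label{lemma:kick}
If $r$ is small enough with respect to $\delta$, then $J(E\cap A)\subset E_+$.
\end{lemma}
\begin{proof}
Let $p'\in\sigma\cap B(x_0,5\rho)$, so that $f(p')=\tilde f(p')$. By~\eqref{eq:inward}, every function $y_i\circ\tilde f^{-1}$ is at least $\delta$ at the point $f(p')+\delta w$. This point therefore lies in $f(\sigma)$, where $f^{-1}=\tilde f^{-1}$, and $\mu(J(p'))\geq\delta$.

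If $p\in E\cap A$, then $p'=p+2Lrv$ lies in $\sigma$, and in $B(x_0,5\rho)$ for $r$ small. Hence
$$
\mu(J(p))\geq\mu(J(p'))-L^3|p-p'|\geq\delta-2L^4|v|\,r,
$$
which exceeds $Lr$ for $r$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slide}]
We choose the parameters in the following order. First take an integer $N$ and $\eta\in(0,1/L]$ such that, with $h=a/N$,
\begin{equation}\label{eq:budget}
Ch+\eta a+L|w|ah\leq\epsilon.
\end{equation}
Put $\delta=h^2$, which is as small as needed if $N$ is large. Next take $r$ as in Lemma~\ref{lemma:kick}. Finally take an integer $q$ so large that a drift $D$ exists with $s=h/q$. The map
$$
(J\circ D^q)^N
$$
is of the form $f^{-1}\Gamma f$ with $\Gamma\in\Ham_c(\RR^{2n})$. It consists of $N$ \emph{blocks}, each made of $q$ drifts followed by one kick.

Follow the orbit of a point $p\in B$, as long as it stays in $A$. Call a block \emph{exceptional} if one of its drifts is applied to a point at distance less than $r$ from $\tau$. There is at most one exceptional block. Indeed, by Lemma~\ref{lemma:drift}, the orbit lies in $E$ after the last drift of the first exceptional block. By Lemma~\ref{lemma:kick}, the kick sends it into $E_+$. By both lemmas it then stays in $E_+$, hence at distance more than $r$ from $\tau$.

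We now compare the orbit with the exact translation. By~\eqref{eq:drift}, the drifts of the exceptional block contribute an error at most $Ch$, and all the other drifts together at most $\eta a$. By~\eqref{eq:kick}, the kicks contribute at most $NL|w|\delta=L|w|ah$. The total error is at most $\epsilon$ by~\eqref{eq:budget}, at every stage of the composition. The segment $p+[0,a]v$ lies within $2\rho$ of $x_0$. So the orbit stays within $3\rho$ of $x_0$, and never leaves $A$. It ends within $\epsilon$ of $p+av$.
\end{proof}

This proves Theorem~\ref{theo:local}.

\subsection{Proof of Theorem~\ref{theo:main}}
We may assume that $U$ is star-shaped with respect to the origin. Let $A\subset U$ be compact and $\epsilon>0$. By Theorem~\ref{theo:local}, $f$ is smoothable on a closed ball $B$ about the origin. Choose $T>0$ such that $e^{-T}A\subset B$.

The family $f_t(x)=f(e^tx)$, for $t\in[-T,0]$ and $x\in U$, is tame of weight $2$, and every time is regular. Its members are locally smoothable by Theorem~\ref{theo:local}. Corollary~\ref{cor:follow} gives a smooth embedding $\Gamma$ of a neighborhood of $f(e^{-T}A)$, such that
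$$
\Gamma^*\omega'=e^{2T}\omega'\quad\text{and}\quad d\big(\Gamma f(e^{-T}x),f(x)\big)\leq\epsilon\ \text{ for }x\in A.
$$
Let $g$ be a smooth symplectic embedding, close enough to $f$ on $B$. Then
$$
x\longmapsto\Gamma\big(g(e^{-T}x)\big)
$$
is a smooth symplectic embedding of a neighborhood of $A$, which is within $2\epsilon$ of $f$ on $A$.

Assume that $M'=\RR^{2n}$. We apply the above to the closure of a star-shaped open set containing $A$ and relatively compact in $U$. We conclude by the \emph{extension after restriction principle} (cf.~\cite[\S3.3]{MS}): a smooth symplectic embedding of a star-shaped open set into $\RR^{2n}$ agrees, on any compact subset, with an element of $\Ham_c(\RR^{2n})$.\qed

\subsection{Proof of Corollary~\ref{cor:main}}
One implication of (1) is Theorem~\ref{theo:local}. The other one is the Eliashberg--Gromov theorem~\cite[\S2.2]{HZ}: a locally uniform limit of symplectic embeddings has a symplectic derivative wherever it is differentiable. For (3), we apply Theorem~\ref{theo:main} to each component. Close enough approximations of disjoint compact images are disjoint.

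Piecewise linear symplectomorphisms of $\RR^{2n}$ lie in $\scrS(\RR^{2n})$ by Theorem~\ref{theo:main}. Their density is Gratza's theorem~\cite{Gra}. For completeness, here is a proof, by the method of shears used by Turaev~\cite{Tur}.

On a given compact set, a symplectomorphism agrees with an element of $\Ham_c(\RR^{2n})$. We approximate its Hamiltonian, in the $\cC^2$-norm on a large ball, by one which is piecewise constant in time and polynomial in space. A polynomial is a linear combination of powers of linear forms $\ell$. By Trotter's formula, our map is therefore approximated on the compact set by a finite composition of shears
$$
x\longmapsto x+P(\ell(x))X_\ell,
$$
where $P$ is a polynomial in one variable. Replacing each $P$ by a close piecewise affine function gives piecewise linear symplectomorphisms. This proves (2).\qed

\subsection{Proof of Theorem~\ref{theo:isotopy}}
The isotopy is a tame family of weight $0$, whose members are locally smoothable by Theorem~\ref{theo:local}. We apply Corollary~\ref{cor:follow} with $A=U=M$. In this case the vector fields $Y$ of Lemma~\ref{lemma:step} are globally defined. So $\Gamma$ is a product of Hamiltonian diffeomorphisms and of flows of symplectic vector fields, and it is Hamiltonian if the isotopy is. This proves (1). Statement (2) follows from Theorem~\ref{theo:local} and Lemma~\ref{lemma:conj}, applied to the homeomorphism and to its inverse.\qed

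\section{Polyhedral Lagrangian surfaces}\label{sec:surf}

We write $\scrS=\scrS(\RR^4)$. It is a group, and $\Ham_c(\RR^4)$ is dense in it by the extension after restriction principle. The flow of a compactly supported Hamiltonian of class $\cC^{1,1}$ lies in $\scrS$. Indeed, by Gronwall's lemma it is the uniform limit of the flows of the regularized Hamiltonians.

\subsection{Rounding the edges}
\begin{lemma}\label{lemma:edges}
Let $K$ be a polyhedral Lagrangian surface. There is an element of $\scrS$ which fixes the vertices and takes $K$ to a surface $K'$, which is smooth and Lagrangian away from the vertices. Near each vertex, $K'$ is the cone over a smooth Legendrian knot in $S^3$, with the same knot type as the link of $K$.
\end{lemma}
\begin{proof}
For each edge, choose affine symplectic coordinates $(q_1,q_2,p_1,p_2)$ in which the edge is the segment $[0,1]$ of the $q_1$-axis. The two adjacent triangles lie in the hyperplane $p_1=0$, and project into two distinct rays of the $(q_2,p_2)$-plane. After a rotation of this plane, these rays form the graph $p_2=c|q_2|$. So, near the open edge, $K$ is the graph $p=dS(q)$, where $S=\frac c2q_2|q_2|$.

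Let $\nu(q_1)$ be a smooth positive function on $(0,1)$, equal to $q_1$ near $0$ and to $1-q_1$ near $1$. For $\epsilon$ small, the sets
$$
\{0<q_1<1,\ |q_2|\leq\epsilon\nu,\ |p|\leq\epsilon\nu\}
$$
associated to the various edges are disjoint, and $K$ agrees with the graph in each of them. Let $\chi:\RR\to[0,1]$ be a smooth function, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. For $0<\delta\ll\epsilon$, put
$$
R(q)=-\chi\Big(\frac{q_2}{\delta\nu}\Big)S(q),\qquad H=-\chi\Big(\frac{|p|}{\epsilon\nu}\Big)R(q).
$$
The function $S+R$ is smooth for $0<q_1<1$, and both $dS$ and $dR$ are $O(\delta\nu)$ on the support of $R$. The function $H$, extended by zero, is homogeneous of degree $2$ near each end of the edge. It is therefore of class $\cC^{1,1}$, with compact support.

For $\delta$ small, the flow of $H$ moves the graph of $dS$ through the graphs of $d(S+tR)$, since these stay in $\{|p|\leq\epsilon\nu/2\}$ over the support of $R$. We take the time one map of the sum of these Hamiltonians over all edges. Near each vertex it commutes with dilations. So $K'$ is conical there, and the knot type of the link is unchanged. The link of a smooth Lagrangian cone is Legendrian.
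\end{proof}

\subsection{Counting the vertices}
Let $\Lambda_1,\dots,\Lambda_V$ be the Legendrian links of $K'$, and let $\tb$ denote the Thurston--Bennequin number. The following formula is well known for Lagrangian surfaces with conical points (cf.~\cite{Giv,NS}).

\begin{lemma}\label{lemma:euler}
If $K$ is orientable, its Euler characteristic is
$$
\chi(K)=\sum_{i=1}^V\big(\tb(\Lambda_i)+1\big).
$$
\end{lemma}
\begin{proof}
Remove from $K'$ a small ball about each vertex. On the remaining surface, choose a vector field $\xi$ with nondegenerate zeroes, which is radial near the balls. The sum of its indices is $\chi(K)-V$.

Push this surface off along $i\xi$, using the complex structure of $\RR^4=\mathbb C^2$. On each small sphere, this replaces $\Lambda_i$ by its Reeb push-off. Coning off the new boundary gives a cycle, whose intersection number with $K'$ is zero. Each vertex contributes the linking number of $\Lambda_i$ with its push-off, that is $\tb(\Lambda_i)$. Each zero of $\xi$ contributes the opposite of its index, because multiplication by $i$ is an orientation reversing isomorphism from the tangent to the normal bundle of a Lagrangian surface. Hence $\sum\tb(\Lambda_i)-(\chi(K)-V)=0$.
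\end{proof}

\subsection{Examples}\label{sec:examples}
The product of two polygonal arcs of $\RR^2$ is Lagrangian in $\RR^2\times\RR^2$. So any surface contained in a product of two planar graphs is a polyhedral Lagrangian surface. Surfaces in products of graphs are classical in topology (cf.~\cite{KKS}), and provide the examples that we need.

Let $m\geq2$. Join two points of $\RR^2$ by polygonal arcs $a_i$, for $i\in\ZZ/m$, which have disjoint interiors, are numbered in cyclic order, and are oriented in the same direction. Put
$$
K_m=\bigcup_{i\in\ZZ/m}(a_i\times a_i)\cup(a_i\times a_{i+1}).
$$
This is a union of $2m$ squares, with $4m$ sides and $4$ corners. Each side belongs to two squares, and at each corner the $2m$ squares form a single cycle. The chain $\sum(a_i\times a_i-a_i\times a_{i+1})$ has no boundary. So $K_m$ is a closed orientable surface with $\chi(K_m)=4-2m$, that is, of genus $m-1$.

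Away from the corners, $K_m$ is locally a product of two arcs. Near a corner, we apply a homogeneous homeomorphism to each factor, so that $a_i$ becomes the ray of angle $2\pi i/m$ in the first factor, and of angle $2\pi(i-\frac12)/m$ in the second one. The projection $(z_1,z_2)\mapsto z_1+z_2$ then maps the $2m$ quadrants homeomorphically onto $2m$ consecutive sectors which fill the plane. So the cone is a graph over a plane and its link is unknotted. Hence $K_m$ is locally flat.

\subsection{Proof of Theorem~\ref{theo:surf}}
The last statement was proved at \S\ref{sec:examples}. A smoothly embedded, closed, orientable Lagrangian surface of $\RR^4$ has zero Euler characteristic, as in Lemma~\ref{lemma:euler} with no vertices. So only tori can be approximated.

Assume that $K$ is a torus. The links $\Lambda_i$ are unknotted, so they satisfy Bennequin's inequality~\cite{Ben}
$$
\tb(\Lambda_i)+|\rot(\Lambda_i)|\leq-1,
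$$
where $\rot$ is the rotation number. Since $\chi(K)=0$, Lemma~\ref{lemma:euler} forces $\tb(\Lambda_i)=-1$ and $\rot(\Lambda_i)=0$ for all $i$. By the theorem of Eliashberg and Fraser~\cite{EF}, topologically trivial Legendrian knots of the standard sphere are classified by $\tb$ and $\rot$. Hence there is a contact isotopy of $S^3$ taking $\Lambda_i$ to the link of a Lagrangian plane.

Taking the vertex as origin, this isotopy lifts to a flow on $\RR^4\setminus\{0\}$, whose Hamiltonian is smooth and homogeneous of degree $2$. We multiply this Hamiltonian by a cutoff function, equal to $1$ near the vertex and supported in a small ball. The result is of class $\cC^{1,1}$, and is smooth away from the vertex. Its time one map lies in $\scrS$, is a smooth symplectomorphism away from the vertex, and takes the germ of $K'$ at the vertex to the germ of a plane.

Doing this at all the vertices takes $K'$ to a smooth Lagrangian torus $L$. Therefore $K=\Phi(L)$ with $\Phi\in\scrS$. The restrictions to $L$ of smooth approximations of $\Phi$ are smooth Lagrangian embeddings, which converge to a parametrization of $K$.\qed

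\subsection{Proof of Theorem~\ref{theo:class}}
We use two results on closed exact Lagrangian submanifolds of the cotangent bundle of the $2$-torus. They meet the zero section, by Gromov~\cite{Gro85}. They are Hamiltonian isotopic to the zero section, by Dimitroglou Rizell, Goodman and Ivrii~\cite[Theorem B]{DGI}. The exactness argument in the next lemma is due to Benci and Sikorav (cf.~\cite{Sik,BO}).

\begin{lemma}\label{lemma:nearby}
Let $L_0,L_1\subset\RR^4$ be smooth Lagrangian tori. Assume that there are $\Phi_j\in\scrS$ whose restrictions to $L_0$ converge uniformly to a homeomorphism $\Theta:L_0\to L_1$. Then $L_0$ and $L_1$ are Hamiltonian isotopic.
\end{lemma}
\begin{proof}
By density, we may assume that $\Phi_j\in\Ham_c(\RR^4)$. Identify a neighborhood of $L_1$ with a disc bundle in $T^*L_1$, for a flat metric on $L_1$. Let $\lambda_1$ be the Liouville form of $T^*L_1$, and $\lambda$ a primitive of the symplectic form of $\RR^4$, with signs chosen so that $\lambda_1-\lambda$ is closed.

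For $j$ large, $\Phi_j(L_0)$ lies in the disc bundle of radius $\epsilon_j$, where $\epsilon_j\to0$, and $\Phi_j|_{L_0}$ is homotopic to $\Theta$ there. Hence the class
$$
[\Phi_j^*\lambda_1|_{L_0}]=[\lambda|_{L_0}]+\Theta^*[\lambda_1-\lambda]\in H^1(L_0,\RR)
$$
does not depend on $j$. Write it as $\Theta^*[\gamma]$, where $\gamma$ is a constant $1$-form on $L_1$. The translate $\Phi_j(L_0)-\gamma$ is exact in $T^*L_1$, so it meets the zero section. Thus $|\gamma|\leq\epsilon_j$ for all large $j$, and $\gamma=0$.

So $\Phi_j(L_0)$ is exact, and there is an isotopy of exact Lagrangian tori of $T^*L_1$ from $\Phi_j(L_0)$ to $L_1$. We first contract $\Phi_j(L_0)$ along the fibers by a small factor, and then follow the isotopy contracted by the same factor. This is an exact Lagrangian isotopy inside the neighborhood of $L_1$. It extends to a compactly supported Hamiltonian isotopy.
\end{proof}

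Let $K_0=\Phi_0(L_0)$ and $K_1=\Phi_1(L_1)$, where $L_0$, $L_1$ are smooth Lagrangian tori and $\Phi_0,\Phi_1\in\scrS$. Let $P_j$ be a sequence as in (2). By Theorem~\ref{theo:main}, the maps $\Phi_1^{-1}P_j\Phi_0$ lie in $\scrS$. Their restrictions to $L_0$ converge to a homeomorphism onto $L_1$. By Lemma~\ref{lemma:nearby}, $L_0$ and $L_1$ are Hamiltonian isotopic. The case $K_0=K_1$ and $P_j=\id$ gives the uniqueness of the smoothing.

Conversely, assume that $\varphi(L_0)=L_1$ for a Hamiltonian diffeomorphism $\varphi$. Then $\Phi_1\varphi\Phi_0^{-1}\in\scrS$ maps $K_0$ onto $K_1$. It is a limit of piecewise linear symplectomorphisms by Corollary~\ref{cor:main}.\qed

\end{document}
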